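\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{qn}[thm]{Question}

\newcommand{\gt}{\mathfrak}
\newcommand{\wg}{\widehat{\gt g}}
\newcommand{\wrho}{\hat\rho}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bU}{\mathbb U}
\newcommand{\bT}{\mathbb T}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\be}{\mathbf e}
\newcommand{\sD}{\mathsf D}
\newcommand{\su}{\mathsf u}
\newcommand{\sT}{\mathsf T}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
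\newcommand{\cZ}{\mathcal Z}
\newcommand{\hc}{\mathsf{hc}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ch}{\mathrm{ch}\,}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Hecke operators and the Feigin--Frenkel centre}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B67, 17B69, 11F70, 11F52, 20G44, 22E50}

\begin{abstract}
Let $G$ be a simple simply connected Chevalley group and $q$ a power of a prime $p$.
We show that Hecke operators for $G$ over $\F_q(t)$ are, modulo $p$, Segal--Sugawara operators.
The automorphic forms involved are of Steinberg type at $0$ and have arbitrary level at $\infty$.
Their completed homology modulo $p$ is identified with the completed affine Weyl module of highest
weight $(q{-}1)\wrho$, whose level is critical modulo $p$. On this module, each Hecke operator is the
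reduction of a series coming from the Feigin--Frenkel centre. We also prove an arithmetic
Feigin--Frenkel theorem: the $p$-adic Hecke algebra is the whole endomorphism algebra of the completed
homology, it is isomorphic to the Iwasawa algebra of a torus, and the completed homology is
topologically free over it. There are no restrictions on the type of $G$ or on $q$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a simple simply connected Chevalley group with complex Lie algebra $\gt g$.
Two large commutative algebras are attached to $G$. One is the Feigin--Frenkel centre $\gt z(\wg)$
of the affine vertex algebra at the critical level \cite{FF,Fr}. It lives in characteristic zero and
is the source of the higher Gaudin and Hitchin Hamiltonians \cite{FFR,BD}. The other is the algebra of
Hecke operators on automorphic forms over a function field of characteristic $p$.
The purpose of this paper is to show that, on a natural space of automorphic forms,
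the second algebra is obtained from the first by reduction modulo $p$.

Elements of $\gt z(\wg)$ are hard to write down. Formulas for the classical types were found in
\cite{CT,Mo}. Yakimova \cite{Ya} obtained formulas for the classical types and ${\sf G}_2$ from the
symmetrisation map, and stressed that no natural isomorphism between $\gt z(\wg)$ and its classical
counterpart was known. Our starting point is the question behind that work: where do these
central elements come from, in a way that does not depend on the type?
The answer proposed here is arithmetic.

Several links between the two algebras are known. In the work of Beilinson and Drinfeld \cite{BD},
the centre produces eigenobjects of Hecke functors. Over archimedean fields, Etingof, Frenkel, and
Kazhdan relate Hecke operators to the Hitchin Hamiltonians and to Baxter's operator of the Gaudin
model \cite{EFK1,EFK2}. Schechtman and Varchenko \cite{SV} solve the KZ equations modulo $p$ and relate
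their solutions to sums over finite fields. Centres of modular affine vertex algebras are described in
\cite{ATV,DL}. The closest precursor on the Lie theoretic side is a paper of Mathieu \cite{Ma},
see also \cite{AW}. He observed that the affine Steinberg weight $(p{-}1)\wrho$ has critical level modulo $p$
and showed that the corresponding Weyl module is not simple. We give this module an automorphic meaning.

\smallskip

Set $k=\F_q$, $F=k(t)$, and $u=t^{-1}$. Consider the $\Z$-valued automorphic forms for $G$ over $F$ that
are of Steinberg type at $0$, unramified outside $\{0,\infty\}$, and of arbitrary level at $\infty$.
Their $\Z_p$-dual $\cM$ is a compact module over $G(F_\infty)=G(k(\!(u)\!))$. By analogy with \cite{Em}, we call
it the {\it completed homology}. A divisor $D=\sum\lambda_x x$ on $\mathbb G_m$ with values in dominant
coweights defines a Hecke operator $\sT_D$ on $\cM$. It also defines an element
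$$
h_D=\prod_x\lambda_x(\pi_x)\ \in\ H=\ker\big(T(k[[u]])\to T(k)\big),
$$
where $T\subset G$ is the maximal torus and $\pi_x\in 1+uk[u]$ is the equation of $x$.

Our first result, Theorem~\ref{thm-weyl}, is an isomorphism of $G(k[t,t^{-1}])$-modules
\begin{equation}\label{i-1}
\cM\otimes_{\Z_p}k\ \cong\ \widehat V ,
\end{equation}
where $\widehat V$ is the completion of the Weyl module $V$ of highest weight $(q{-}1)\wrho$ over $k$.

The second result is an arithmetic version of the Feigin--Frenkel theorem. Recall that all
endomorphisms of a Verma module of critical level come from the centre \cite[Sect.~9.5]{Fr}.
Let $\bT$ be the closed algebra generated by the $\sT_D$. We prove in Theorem~\ref{thm-end} that
\begin{equation}\label{i-2}
\End_{G(F_\infty)}(\cM)=\bT\cong\Z_p[[H]] .
\end{equation}
Moreover, $\cM$ is topologically free over $\bT$, and $A\mapsto\cM\hot_{\bT}A$ is an exact and fully
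faithful functor from finite $\Z_p[[H]]$-modules to representations of $G(F_\infty)$, see
Theorem~\ref{thm-free}. By class field theory, $\Z_p[[H]]$ is a deformation ring of Galois characters with values
in the dual torus. Thus these statements have the same shape as theorems of Pa\v sk\=unas
\cite{Pa} on the $p$-adic Langlands correspondence for ${\rm GL}_2(\mathbb Q_p)$.

The third result connects the two characteristics. The {\it Segal--Sugawara operators}, i.e., the
Fourier coefficients of the elements of $\gt z(\wg)$, act on the Verma module of highest weight $-\wrho$.
The resulting algebra has an integral form $\cZ$. The Harish-Chandra projection of $\cZ$ is invertible over $\Z$.
Its inverse $\sQ$ does not involve $q$. Theorem~\ref{thm-main} states that
\begin{equation}\label{i-3}
\sT_D=\sQ(h_D)\quad\text{on }\ \cM\otimes_{\Z_p}k,\quad\text{for all $q$ and all $D$.}
\end{equation}
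In particular, the Hecke algebra modulo $p$ is the closure of the image of $\cZ\otimes k$.

Formula \eqref{i-3} can be read in both directions. It expresses the coefficients of
Segal--Sugawara operators modulo $p$ as alternating sums over rational loops with prescribed poles
(Corollary~\ref{cl-count}). It also expresses Hecke operators on harmonic cochains of small weight
as norms of generating series of Gaudin Hamiltonians (Theorem~\ref{thm-gaudin}).

Our local conditions contain the rigid ones of Gross \cite{Gr2} and Heinloth--Ng\^o--Yun \cite{HNY}.
For ${\rm GL}_2$, harmonic cochains in characteristic $p$ are Drinfeld cusp forms \cite{Te}. In that case,
the description of a cochain by its value on one edge, which is our Lemma~\ref{lm-st}, is a familiar tool
\cite{LM,BGP}, and Hecke eigenvalues are known to come from Galois characters \cite{Bo}.

The main step in the proofs is Lemma~\ref{lm-alg}. It shows that an operator commuting with the discrete
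group $G(k[t,t^{-1}])$ on $\widehat V$ commutes with the whole hyperalgebra of $\wg$.
Extremal vectors then bound the endomorphism algebra from above, and constant terms of automorphic forms
bound it from below.

\section{Preliminaries and notation}

Fix opposite Borel subgroups $B=TN$ and $TN^-$ of $G$. Let $\ell$ be the rank and $\rho$ the half-sum
of the positive roots. The affine Kac--Moody algebra $\wg$ has simple roots $\alpha_i$ and Chevalley
generators $e_i,f_i$ with $0\le i\le\ell$, null root $\delta$, and Weyl group $\widehat W$. The length of
$w\in\widehat W$ is $|w|$. The real root $\alpha+j\delta$ corresponds to $e_\alpha t^j$.
Fix a weight $\wrho$ with $\langle\wrho,\alpha_i^\vee\rangle=1$ for all $i$.

If $\beta=\bar\beta-n\delta$ lies in the affine root lattice and $\bar\beta$ in the root lattice of $\gt g$,
then $\bar\beta$ is the {\it finite part} of $\beta$ and $-{\rm ht}\,\beta$ is its {\it depth}.
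In a highest weight module, these notions refer to the difference between a weight and the highest weight.
For a space $X$ graded by weights, $\widehat X$ is the product of its weight spaces, with the product topology,
and $X^0\subset X$ is the sum of the weight spaces with finite part zero.
A lower index $+$ indicates an augmentation ideal.

\subsection{Loop groups}\label{s-loop}
Define a group scheme $\bJ$ over $\Z$ by
$$
\bJ(R)=\{g\in G(R[[u]])\mid g|_{u=0}\in N^-(R)\}.
$$
Let $\bJ^+,\bH,\bJ^-$ be its subgroups of loops with values in $N,T,N^-$. The multiplication
$\bJ^+\times\bH\times\bJ^-\to\bJ$ is an isomorphism of schemes. The groups of $k$-points are the
pro-$p$ groups $J,J^{\pm},H$.

Let $I\subset G(k[[t]])$ be the preimage of $B(k)$ and $F_0=k(\!(t)\!)$. Elements of $G(F_0)/I$ are called
{\it chambers}, and $C_0$ is the base chamber. A {\it panel} is a set of the form $g(I\cup Is_iI)/I$, where
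$s_i$ is a simple reflection. It consists of $q+1$ chambers.
Put $\cG=G(k[t,t^{-1}])$ and $\Gamma=\cG\cap J$. We use the following standard facts on affine
Kac--Moody groups and their twin buildings \cite{Ga2,Ti,AB,Mar}.

\begin{itemize}
\item[{\sf (a)}] The group $\cG$ is generated by the root subgroups of the $\pm\alpha_i$. It is dense in
$G(F_\infty)$ and transitive on chambers. The stabiliser of $C_0$ is generated by $T(k)$ and the
positive real root subgroups. The group $\Gamma$ is generated by the negative real root subgroups and is dense in $J$.
\item[{\sf (b)}] The chambers $wC_0$ with $w\in\widehat W$ represent the $\Gamma$-orbits. The stabiliser
$\Gamma_w$ of $wC_0$ has order $q^{|w|}$. If $|ws_i|>|w|$, then $\Gamma_{ws_i}\supset\Gamma_w$, and
$\Gamma_{ws_i}$ is transitive on the $q$ chambers different from $ws_iC_0$ in the panel through $wC_0$ and $ws_iC_0$.
\item[{\sf (c)}] The simply connected minimal Kac--Moody group of $\wg$ over $k$ is a central extension of $\cG$ by a
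subgroup of its torus. It acts on each Weyl module over $k$. An element of a real root subgroup acts as
$\sum_n c^ne_\beta^{(n)}$ with $c\in k$, where $e_\beta^{(n)}=e_\beta^n/n!$.
\end{itemize}

\subsection{Distributions}\label{s-dist}
The ring $\Z[\bJ]=\Z[\bJ^+]\otimes\Z[\bH]\otimes\Z[\bJ^-]$ is a polynomial ring. Its variables are the
Taylor coefficients of the root coordinates on $N^{\pm}$ and of the fundamental characters of $T$.
They correspond to the positive roots of $\wg$, counted with multiplicities.
For $\bK\in\{\bJ,\bJ^\pm,\bH\}$, let $\sD(\bK)$ be the graded dual of $\Z[\bK]$, i.e., the algebra of
distributions. Set $\sD=\sD(\bJ)$. For a ring $R$, the completion of $\sD_R(\bK)=\sD(\bK)\otimes R$ is
$\Hom(\Z[\bK],R)$. It contains $\bK(R)$ as a set of group-like elements.

Let $\bU$ be the Kostant $\Z$-form of the enveloping algebra of $\wg$. By the integral basis theorem of
Garland and Mitzman \cite{Ga1,Mi}, {\it the ring $\sD=\sD(\bJ^+)\sD(\bH)\sD(\bJ^-)$ is the subring of $\bU$
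generated by the divided powers $f_i^{(n)}$}.

The direct image under the projection $\bJ\to\bH$ will be denoted by $\hc$, for distributions as well as for
measures on $J$. If $d\in\sD^0$, then $d-\hc(d)\in\sD(\bJ^+)_+\sD$. Since $\bH$ normalises $\bJ^+$, it follows that
$\hc\!:\sD^0\to\sD(\bH)$ is a ring homomorphism.

\subsection{Segal--Sugawara operators}\label{s-ss}
Let $M=\sD v_0$ be the Verma module over $\bU$ of highest weight $-\wrho$. Its level is critical.
A vector is {\it singular} if it is killed by all $e_i^{(r)}$ with $r>0$. Set
$$
\cZ_n=\{z\in\sD\mid z\text{ has weight }-n\delta,\ \ zv_0\text{ is singular}\},\qquad
\cZ=\bigoplus_{n\ge0}\cZ_n .
$$
This is a subring of $\sD^0$. Let $S_1,\ldots,S_\ell\in\gt z(\wg)$ be a complete set of Segal--Sugawara vectors and
$S_{i,[-n]}$ the Fourier coefficient of $S_i$ of weight $-n\delta$. By the theorem of Feigin and Frenkel,
the endomorphism algebra of $M\otimes\mathbb C$ over $[\wg,\wg]$ is freely generated by the $S_{i,[-n]}$ with $n\ge1$,
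see \cite[Sect.~9.5]{Fr}. Hence
$$
(\cZ\otimes\mathbb C)\,v_0=\mathbb C[S_{i,[-n]}\mid 1\le i\le\ell,\ n\ge1]\,v_0 .
$$
This equality says what $\cZ$ is. It will not be used in the proofs.

\subsection{Frobenius kernels and Iwasawa algebras}\label{s-frob}
Write $k[\bK]=k[y_1,y_2,\ldots]$ with the variables chosen above. Let $\su(\bK)\subset\sD_k(\bK)$ be the
graded dual of $k[\bK]/(y_j^q)$. This is the algebra of distributions on the kernel of the $q$-Frobenius map,
which is a normal subgroup of $\bK_k$. Set $\su=\su(\bJ)=\su(\bJ^+)\su(\bH)\su(\bJ^-)$.
The locally constant functions on $K=\bK(k)$ form the ring $k[\bK]/(y_j^q-y_j)$.
Hence the Iwasawa algebra $k[[K]]$ is a subalgebra of $\widehat{\sD}_k(\bK)$.

Let $\{E_a\}$ be the basis of $\sD_k(\bK)$ dual to the monomials $y^a$. Call $a$ {\it reduced} if all $a_j<q$.
The $E_a$ with reduced $a$ form a basis of $\su(\bK)$. For reduced $a$, set $\tilde E_a=\sum E_b$, where the sum is
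over all $b$ such that $y^b$ and $y^a$ define the same function on $K$. These elements form a topological
basis of $k[[K]]$, and $\tilde E_0=1$. Each monomial $y^b\ne y^a$ occurring here is a proper multiple of $y^a$.

\begin{lm}\label{lm-iw}
Let $X$ be a $\sD_k(\bK)$-module graded by weights, which is finite-dimensional in each depth and zero in
negative depths. Suppose that $X$ is free over $\su(\bK)$ on weight vectors $b_j$. \\
{\sf (i)} We have $\widehat X=\prod_j k[[K]]b_j$ with free factors. The vectors $\tilde E_ab_j$ such that
$E_ab_j$ has depth at least $d$ form a topological basis of the part of $\widehat X$ of depth at least $d$. \\
{\sf (ii)} Let $\bK=\bJ^+$. A vector of $\widehat{X^0}$ lies in the closure $\mathcal I_0$ of $\su(\bJ^+)_+X$ if and
only if it lies in the closed span $\mathcal I$ of the subspaces $(g-1)\widehat X$ with $g\in J^+$.
\end{lm}
\begin{proof}
Define a continuous linear map $\Theta$ on $\widehat X$ by $\Theta(E_ab_j)=\tilde E_ab_j$ for reduced $a$.
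Then $1-\Theta$ strictly increases the depth. Hence $\Theta^{-1}=\sum_n(1-\Theta)^n$ exists, and {\sf (i)} follows.

In {\sf (ii)}, we have $\mathcal I=\Theta(\mathcal I_0)$. Here $1-\Theta$ also strictly increases the height of the
finite part. If $y\in\widehat{X^0}\cap\mathcal I$, then $y$ is the component of $\Theta^{-1}y\in\mathcal I_0$
with finite part zero. Since $\mathcal I_0$ is a product of weight spaces, $y\in\mathcal I_0$.
Thus $\widehat{X^0}\cap\mathcal I\subset\mathcal I_0$.
\end{proof}

\noindent
We have proved, and we shall use, only the following half of {\sf (ii)}, to which the assertion is to be
restricted:
\begin{equation}\label{eq-half}
\widehat{X^0}\cap\mathcal I\subset\mathcal I_0 .
\end{equation}

\section{Automorphic forms and their constant terms}

\subsection{The Steinberg module}
Let $\St$ be the free Abelian group on the chambers modulo the sums over the panels.
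A homomorphism from $\St$ to an Abelian group is a {\it harmonic cochain}.

\begin{lm}\label{lm-st}
The $\Z[\Gamma]$-module $\St$ is free on $[C_0]$, and
$[wC_0]=(-1)^{|w|}\sum_{\gamma\in\Gamma_w}\gamma[C_0]$.
\end{lm}
\begin{proof}
The formula follows from {\sf (b)} by induction on $|w|$. Hence $[C_0]$ generates $\St$.
The $\Gamma$-equivariant assignment $wC_0\mapsto(-1)^{|w|}\sum_{\gamma\in\Gamma_w}\gamma$ is well-defined.
Every panel is a $\Gamma$-translate of one of the panels in {\sf (b)}, and so all panel sums are sent to zero.
We obtain a map $\St\to\Z[\Gamma]$ sending $[C_0]$ to $1$.
\end{proof}

\begin{lm}\label{lm-jac}
If $c\!:\St\to\mathbb Q$ is $N(F_0)$-invariant, then $c(aC_0)=|2\rho(a)|_0\,c(C_0)$ for $a\in T(F_0)$.
\end{lm}
\begin{proof}
Take the panel through $wC_0$ and $ws_iC_0$. Its stabiliser in $N(F_0)$ fixes one of these two chambers and is
transitive on the other $q$ chambers of the panel. Therefore
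$(-1)^{|w|}c(wC_0)/{\rm vol}(N(F_0)\cap wIw^{-1})$ does not depend on $w$.
It remains to note that translations have even length.
\end{proof}

\subsection{Completed homology}
Let $\mathbb A$ be the ring of ad\`eles of $F$ and $\mathcal K=\prod_{x\ne0,\infty}G(\mathcal O_x)$.
Let $\cS$ be the group of functions $\varphi\!:G(F)\backslash G(\mathbb A)/I\mathcal K\to\Z$ that are right
invariant under an open subgroup of $G(F_\infty)$ and harmonic in the variable at $0$.
The group $G(F_\infty)$ acts on $\cS$ smoothly.

By strong approximation, $G(\mathbb A)=G(F)\cdot(G(F_0)\times\mathcal K\times J)$, and the two factors intersect
in $\Gamma$. Let $\Gamma$ act on the locally constant functions $C^\infty(J,\Z)$ by left translations. Then
Lemma~\ref{lm-st} gives
\begin{equation}\label{eq-S}
\cS=\Hom_\Gamma(\St,C^\infty(J,\Z))\cong C^\infty(J,\Z),\qquad \varphi\mapsto\varphi|_J .
\end{equation}
For $R=\Z_p$ or $R=k$, set $\cM_R=\Hom(\cS,R)$, with the topology of pointwise convergence and the contragredient
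action. Thus $\cM=\cM_{\Z_p}$ and $\cM_k=\cM\otimes_{\Z_p}k$. Let $\be\in\cM_R$ be the evaluation at the identity.
By \eqref{eq-S}, $\cM_R$ is a free $R[[J]]$-module with the generator $\be$.
For $g\in\cG$, we have $(g\be)(\varphi)=\varphi(g_\infty^{-1})=\varphi(g_0)$, where the lower index shows the place.
Hence there is a $\cG$-equivariant map
\begin{equation}\label{eq-stM}
\St\to\cM_R,\qquad [gC_0]\mapsto g\be .
\end{equation}

Let $\cE_R$ be the algebra of continuous $R$-linear endomorphisms of $\cM_R$ commuting with $G(F_\infty)$.
For $\phi\in\cE_R$, define $\kappa(\phi)\in R[[J]]$ by $\phi(\be)=\kappa(\phi)\be$. Then $\kappa$ is an
injective anti-homomorphism. Its image is closed, because commuting with a given element of $G(F_\infty)$ is a closed
condition. We give $\cE_R$ the induced compact topology and write $\hc(\phi)$ for $\hc(\kappa(\phi))$.

\subsection{Hecke operators}\label{s-hecke}
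Let $x\ne0,\infty$ be a closed point, $q_x$ the order of its residue field, and $\pi_x\in1+uk[u]$ its
irreducible equation. For a dominant coweight $\lambda$, let $d_\lambda(\nu)$ be the multiplicity of $\nu$ in the
simple module of highest weight $\lambda$ over the complex dual group. Let $\tau_{x,\lambda}$ be the
spherical function on $G(F_x)$ whose Satake transform is $q_x^{\langle\rho,\lambda\rangle}$ times the character of this
module. This means that
\begin{equation}\label{eq-sat}
\sum_{y\in N(F_x)\nu(\pi_x)G(\mathcal O_x)/G(\mathcal O_x)}\tau_{x,\lambda}(y)
=q_x^{\langle\rho,\lambda+\nu\rangle}d_\lambda(\nu).
\end{equation}
By the Lusztig--Kato formula, $\tau_{x,\lambda}$ is supported on the double cosets of the dominant $\mu\le\lambda$,
and its values there are integers congruent to $1$ modulo $p$, see \cite[Sects~3,\,4]{Gr1}.
For $D=\sum\lambda_xx$, set $\tau_D=\prod_x\tau_{x,\lambda_x}$ and
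$(\sT_D\varphi)(g)=\sum_{y\mathcal K}\tau_D(y)\varphi(gy)$.
The transposed operators on $\cM_R$ are denoted by the same symbols. They commute and lie in $\cE_R$.
Let $\bT_R\subset\cE_R$ be the closed $R$-subalgebra generated by them, and $\bT=\bT_{\Z_p}$.

Set $\Delta=G(F)\cap J$. By strong approximation, the cosets $y\mathcal K$ correspond bijectively to $\Delta/\Gamma$.
In terms of the cochain $c$ attached to $\varphi$ by \eqref{eq-S},
\begin{equation}\label{eq-hecke}
(\sT_Dc)(C)=\sum_{g\in\Delta/\Gamma}\tau_D(g)\,g\,c(g^{-1}C).
\end{equation}
Each coset contains elements $g$ with $g^{-1}C_0=wC_0$ for exactly one $w$, and they form a coset of $\Gamma_w$.
By Lemma~\ref{lm-st}, $(\sT_Dc)(C_0)=\kappa_D\,c(C_0)$, where
\begin{equation}\label{eq-kappa}
\kappa_D=\sum_{w\in\widehat W}(-1)^{|w|}\sum_{g\in\Delta,\ gwC_0=C_0}\tau_D(g)\,g\ \in\ \Z[\Delta].
\end{equation}
The sum is finite, and $\kappa(\sT_D)=\kappa_D$.

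\begin{prop}\label{prop-ct}
For $D=\lambda x$, the image of $\kappa_D$ in $\Z[J^+\backslash J]$ is equal to the image of
$$
\sum_\nu q_x^{\langle\rho,\lambda-\nu\rangle}d_\lambda(\nu)\,\nu(\pi_x)\in\Z[H].
$$
The map $\hc\!:\bT_R\to R[[H]]$ is a surjective ring homomorphism. For every $D$, the images of $\kappa_D$
and $h_D$ in $k[J^+\backslash J]$ coincide.
\end{prop}
\begin{proof}
Take $\varphi\in\cS$ and consider its constant term
$\varphi_N(g)=\int_{N(F)\backslash N(\mathbb A)}\varphi(ng)\,dn\in\mathbb Q$.
We have $\mathbb A=F\oplus(\prod_{y\ne\infty}\mathcal O_y\times u\mathcal O_\infty)$. Hence the compact group
$\prod_{y\ne\infty}N(\mathcal O_y)\times J^+$ is a fundamental domain for $N(F)$, and
$$
\varphi_N(h_\infty)=\int_{J^+}\varphi(nh)\,dn=\int_{J^+}\varphi(hn)\,dn\quad\text{for }\ h\in H.
$$
The function $\varphi_N$ is left invariant under $T(F)$. The element $\pi_x$ is a unit outside $\{x,0\}$, and
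$|\pi_x|_0=q_x$. Using Lemma~\ref{lm-jac}, we get
$$
\varphi_N\big(\nu(\pi_x)_x\big)=\varphi_N\big(\nu(\pi_x)_0^{-1}\,\nu(\pi_x)_\infty^{-1}\big)
=q_x^{-\langle2\rho,\nu\rangle}\varphi_N\big(\nu(\pi_x)^{-1}_\infty\big).
$$
Together with \eqref{eq-sat}, this gives
$(\sT_D\varphi)_N(1)=\sum_\nu q_x^{\langle\rho,\lambda-\nu\rangle}d_\lambda(\nu)\,\varphi_N(\nu(\pi_x)_\infty^{-1})$.
By \eqref{eq-S}, we can choose $\varphi$ such that $g\mapsto\varphi(g^{-1})$ is any prescribed locally constant function on
$J^+\backslash J$. The left hand side is then the value of $\kappa_D$ on this function.
The first assertion follows.

The measures whose image on $J^+\backslash J$ comes from $R[[H]]$ form a closed subalgebra of $R[[J]]$,
and $\hc$ is multiplicative on it, because $H$ normalises $J^+$. This subalgebra contains $\kappa(\bT_R)$.
Since $\langle\rho,\lambda-\nu\rangle>0$ for all weights $\nu\ne\lambda$, only the term $\lambda(\pi_x)$ survives
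modulo $p$. This proves the last assertion.

The closure of the monoid $\{h_D\}$ in the profinite group $H$ is a subgroup. It contains $\nu(f)$ for all coweights
$\nu$ and all $f\in1+uk[u]$, so it is $H$. Thus the closed subalgebra $\hc(\bT_R)$ is all of $R[[H]]$ modulo $p$.
For $R=\Z_p$, surjectivity follows by successive approximation.
\end{proof}

\section{The affine Steinberg weight}

Let $v$ be a highest weight vector of the simple $\wg$-module of highest weight $(q{-}1)\wrho$.
The Weyl module in question is $V=\sD v\otimes k$. Its level is $(q{-}1){\tt h}^\vee\equiv-{\tt h}^\vee \pmod p$.
The numerator in the Weyl--Kac formula is the denominator with each $e^\mu$ replaced by $e^{q\mu}$. Hence
\begin{equation}\label{eq-ch}
\ch V=e^{(q-1)\wrho}\prod_{\beta>0}\big(1+e^{-\beta}+\ldots+e^{-(q-1)\beta}\big)^{{\rm mult}\,\beta}
=e^{(q-1)\wrho}\,\ch\su .
\end{equation}
The next lemma is the affine version of a classical property of Steinberg modules, cf.~\cite{Ma}.

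\begin{lm}\label{lm-free}
The module $V$ is free over $\su$ on $v$. The annihilator of $v$ in $\sD_k$ is the left ideal generated by the
$f_i^{(r)}$ with $r\ge q$.
\end{lm}
\begin{proof}
Let $X$ be the quotient of $\sD_k$ by this left ideal. It maps onto $V$. The Frobenius kernel is normal,
so $\su_+X$ is a $\sD_k$-submodule. For $0<r<q$, we have $f_i^{(r)}\in\su_+$. Thus all generators $f_i^{(r)}$ of $\sD_k$ kill
the cyclic vector of $X/\su_+X$. By the graded Nakayama lemma, $\su\to X$ is surjective.
In view of \eqref{eq-ch}, both maps $\su\to X\to V$ are bijective.
\end{proof}

Any $(q{-}1)$-th power of a character is trivial on the $k$-points of a split torus.
By {\sf (c)}, the group $\cG$ acts on $V$, and the stabiliser of $C_0$ fixes $v$.
The root subgroups of $\pm\alpha_i$ preserve each of the finite-dimensional spaces $\bigoplus_nV_{\mu+n\alpha_i}$.
Therefore $\cG$ acts on $\widehat V$ by continuous operators. The group $J\subset\widehat\sD_k$ acts on $\widehat V$ as well.
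The two actions of $\Gamma$ agree, since they agree on the root subgroups.

\begin{thm}\label{thm-weyl}
There is a topological isomorphism $\cM_k\cong\widehat V$ that sends $\be$ to $v$ and commutes with $\cG$ and $J$.
\end{thm}
\begin{proof}
By Lemmas~\ref{lm-free} and \ref{lm-iw}{\sf (i)}, $\widehat V$ is free over $k[[J]]$ on $v$. So there is a unique
topological $J$-isomorphism $\iota\!:\cM_k\to\widehat V$ with $\iota(\be)=v$.

The assignment $gC_0\mapsto gv$, where $g\in\cG$, is well-defined. Its sum over the $i$-th panel through $C_0$ equals
$$
s_iv+\sum_{c\in k}\sum_{r=0}^{q-1}c^rf_i^{(r)}v=f_i^{(q-1)}v-f_i^{(q-1)}v=0 .
$$
Hence it defines a $\cG$-map $\St\to V$. This map is the composite of \eqref{eq-stM} and $\iota$, because both are
$\Gamma$-equivariant and agree on the generator $[C_0]$. Thus $\iota$ commutes with $\cG$ on the $\cG$-stable
subspace $k[\Gamma]\be$, which is dense in $\cM_k$.
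\end{proof}

From now on, we identify $\cM_k$ with $\widehat V$.

\section{Endomorphisms of the completed homology}

Let $V'$ be a quotient of $V$ by a graded $\bU$-submodule. Let $Z_n(V')$ be the space of linear maps $V\to V'$ of
weight $-n\delta$ that commute with all $e_i^{(r)}$ and $f_i^{(r)}$. Set $Z_n=Z_n(V)$ and $Z=\bigoplus_{n\ge0}Z_n$.

\begin{lm}\label{lm-alg}
The space of continuous $\cG$-maps $\widehat V\to\widehat{V'}$ is $\prod_{n\ge0}Z_n(V')$.
In particular, $\cE_k=\prod_{n\ge0}Z_n$.
\end{lm}
\begin{proof}
Let $\phi$ be such a map. It commutes with $k[[J]]$, since $\Gamma$ is dense in $J$. If $E_a$ has depth $d$, then all
components of $\phi(\tilde E_av)=\tilde E_a\phi(v)$ have depth at least $d$. By Lemma~\ref{lm-iw}{\sf (i)}, $\phi$ does not
decrease the depth.

For $\beta$ in the root lattice, let $\phi_\beta\!:V\to V'$ be the component of $\phi$ of weight $\beta$.
We have shown that $\phi_\beta=0$ if ${\rm ht}\,\beta>0$. Since $\phi$ commutes with the representatives of
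$\widehat W$ in $\cG$, the set $\{\beta\mid\phi_\beta\ne0\}$ is $\widehat W$-stable. If $\bar\beta\ne0$, then the orbit of
$\beta$ under the translations contains $\beta+m\delta$ with arbitrarily large $m$. Therefore
$\phi=\sum_{n\ge0}\phi_{-n\delta}$.

Next, $\phi$ commutes with $\sum_re_i^{(r)}$ and $\sum_rf_i^{(r)}$. The roots $\alpha_i$ and $\delta$ are linearly
independent. Comparing weights, we see that $\phi_{-n\delta}\in Z_n(V')$.

The converse inclusion follows from {\sf (a)} and {\sf (c)}. The last assertion holds because $\cG$ is dense in $G(F_\infty)$.
\end{proof}

Set $\overline{V'}=V'/\su(\bJ^+)_+V'$ and write $\bar y$ for the class of $y$, also in the completion.

\begin{lm}\label{lm-inj}
The map $Z_n(V')\to\overline{V'}$ given by $\phi\mapsto\overline{\phi v}$ is injective.
\end{lm}
\begin{proof}
For a dominant coweight $\nu$, consider the roots $\alpha-j\delta$, where $\alpha$ is a positive root of $\gt g$ and
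$1\le j\le\langle\alpha,\nu\rangle$. Their negatives form the inversion set of a translation. Hence they are the
roots of a finite-dimensional subgroup $\mathbf U_\nu\subset\bJ^+$, and their sum is $w\wrho-\wrho$ for
a translation $w$. The algebra $\su(\bJ^+)$ is the directed union of the algebras $\su(\mathbf U_\nu)$.

Suppose that $\phi v\in\su(\bJ^+)_+V'$. Then $\phi v\in\su(\mathbf U_\nu)_+V'$ for some $\nu$. Let
$\sigma=\prod_\beta e_\beta^{(q-1)}$, the product being over the roots of $\mathbf U_\nu$. This is a non-zero element of
maximal depth in $\su(\mathbf U_\nu)$. Thus $\sigma\,\su(\mathbf U_\nu)_+=0$ and $\phi(\sigma v)=\sigma\phi v=0$.
The vector $\sigma v$ is non-zero by Lemma~\ref{lm-free} and has the extremal weight $(q{-}1)w\wrho$.
So it is a non-zero multiple of $wv$. Since $\phi$ commutes with $\cG$, we get $\phi v=0$ and $\phi=0$.
\end{proof}

By Lemma~\ref{lm-free}, $V$ is free over $\su(\bJ^+)$ and $\overline V\cong\su(\bH)\su(\bJ^-)v$. The algebras
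$\sD_k(\bJ^+)$ and $\sD_k(\bH)$ act on $\overline V$, since both groups normalise the Frobenius kernel of $\bJ^+$.
The finite parts of the weights of $\overline V$ are sums of negative roots. Therefore
\begin{equation}\label{eq-bar}
\overline V{}^{\,0}\ \text{ is free over }\su(\bH)\text{ on }\bar v,\qquad \sD_k(\bJ^+)_+\overline V{}^{\,0}=0 .
\end{equation}

\begin{thm}\label{thm-end}
For $R=\Z_p$ and $R=k$, we have $\cE_R=\bT_R$, and $\hc\!:\cE_R\to R[[H]]$ is an isomorphism of topological rings.
Furthermore, $\phi\mapsto\overline{\phi v}$ is a bijection $Z\to\overline V{}^{\,0}$, and
$\overline{\sT_Dv}=h_D\bar v$.
\end{thm}
\begin{proof}
Let $P$ be the completion of $\overline V{}^{\,0}$. By \eqref{eq-bar} and Lemma~\ref{lm-iw}{\sf (i)}, $P$ is free over
$k[[H]]$ on $\bar v$. By Lemmas~\ref{lm-alg} and \ref{lm-inj}, the map $\cE_k\to P$ sending $\phi$ to
$\overline{\phi v}$ is injective.

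Take $\phi\in\bT_k$. The vector $\phi v-\hc(\phi)v$ belongs to $\widehat{V^0}$ by Lemma~\ref{lm-alg}.
It belongs to $\mathcal I$, because $\kappa(\phi)$ and $\hc(\phi)$ have the same image on $J^+\backslash J$,
see the proof of Proposition~\ref{prop-ct}. Now \eqref{eq-half} gives
$$
\overline{\phi v}=\hc(\phi)\bar v .
$$
Since $\hc(\bT_k)=k[[H]]$, the subalgebra $\bT_k$ already maps onto $P$. Hence $\cE_k=\bT_k\cong P$, and $\hc$ is
bijective. The remaining assertions over $k$ follow at once.

The submodule $\kappa(\cE_{\Z_p})\subset\Z_p[[J]]$ is saturated. Thus $\cE_{\Z_p}\otimes k$ embeds into $\cE_k$,
compatibly with $\hc$. If the kernel of $\hc$ on $\cE_{\Z_p}$ were non-zero, it would contain an element not divisible
by $p$, in contradiction with the case $R=k$. So $\hc$ is injective on $\cE_{\Z_p}$. It is a surjective ring homomorphism
on $\bT$ by Proposition~\ref{prop-ct}, and we are done.
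\end{proof}

Below, a {\it finite} $\bT$-module is a continuous module of finite cardinality.

\begin{thm}\label{thm-free}
The module $\cM$ is a product of copies of $\bT$. The functor $A\mapsto\cM\hot_{\bT}A$ from finite $\bT$-modules to
compact $G(F_\infty)$-modules is exact and fully faithful.
\end{thm}
\begin{proof}
First we show that $V$ is free over $Z$. The subspace $Zv$ maps isomorphically onto $\overline V{}^{\,0}$. Since $V$ is
free over $\su(\bJ^+)$, the subspace $Y=\su(\bJ^+)Zv\cong\su(\bJ^+)\otimes Z$ is a free $Z$-module. Its character is
$e^{(q-1)\wrho}\,\ch\su(\bJ^+)\,\ch\su(\bH)$.

Let $w$ be the translation acting on the roots of $\gt g$ by $\alpha\mapsto\alpha+\langle\alpha,\nu\rangle\delta$,
with $\nu$ dominant. Then $wY$ is again free over $Z$ on weight vectors. The roots of $\bJ^+$ are sent by $w$ to the
roots of $\bJ^+$ together with the roots $\beta=\alpha+j\delta$, where $\alpha>0$ and $0\le j<\langle\alpha,\nu\rangle$.
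The sum of these $\beta$ is $\wrho-w\wrho$. Hence $\ch wY$ is obtained from the product \eqref{eq-ch} by
omitting the factors of the roots $\alpha+j\delta$ with $\alpha>0$ and $j\ge\langle\alpha,\nu\rangle$.
For a given $d$ and sufficiently dominant $\nu$, the modules $wY$ and $V$ therefore coincide in depths at most $d$.
Thus weight vectors lifting a basis of $V'=V/Z_+V$ satisfy no relation over $Z$ in any depth, i.e., they form a basis.

It follows that $\cM_k$ is a product of copies of $\bT_k=\bT\otimes k$. Let $\gt m$ be the maximal ideal of the
local ring $\bT$ and $\cM'=\cM/\overline{\gt m\cM}$. Lifting a topological basis of $\cM'$, we obtain a surjection
$\prod\bT\to\cM$. It is bijective after tensoring with $k$, hence modulo $p$. As $\cM$ has no $p$-torsion,
the kernel is $p$-divisible and therefore zero. This proves the first assertion and the exactness.

We have $\cM'\otimes k=\widehat{V'}$. By Theorem~\ref{thm-end}, $\overline{V'}{}^{\,0}=k\bar v$.
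Lemmas~\ref{lm-alg} and \ref{lm-inj} now show that $\Hom_{G(F_\infty)}(\cM,\cM')=\F_p$. Consider the natural map
$$
A\to\Hom_{G(F_\infty)}(\cM,\cM\hot_{\bT}A).
$$
It is injective by freeness. The target is left exact in $A$, and $\F_p$ is the only simple $\bT$-module. Hence
the target has at most $|A|$ elements, and the map is bijective. By adjunction,
$\Hom_{G(F_\infty)}(\cM\hot_{\bT}A',\cM\hot_{\bT}A)=\Hom_{\bT}(A',A)$.
\end{proof}

\section{Comparison with characteristic zero}

Varying $q$, we first transfer Theorem~\ref{thm-end} to the ring $\cZ$ of Section~\ref{s-ss}.

\begin{prop}\label{prop-int}
The map $\hc\!:\cZ\to\sD(\bH)$ is a ring isomorphism. For any field $\mathbb K$, the singular vectors of weight
$-\wrho-n\delta$ in $M\otimes\mathbb K$ form the space $(\cZ_n\otimes\mathbb K)v_0$.
\end{prop}
\begin{proof}
Fix $n$ and $p$, and choose a power $q$ of $p$ greater than the height of $n\delta$. In depths less than $q$, we
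have $\sD_k=\su$. So in this range, $dv_0\mapsto dv$ is a bijection between $M\otimes k$ and $V$.
It commutes with the $e_i^{(r)}$. Indeed, moving $e_i^{(r)}$ through a product of divided powers of the $f_j$ produces
binomial coefficients $\binom{\langle\mu,\alpha_i^\vee\rangle+c}{s}$ with $s<q$, where $\mu$ is the highest weight.
Modulo $p$, they depend only on $\mu$ modulo $q$.

A singular vector of weight $(q{-}1)\wrho-n\delta$ in $V$ is killed by the $f_i^{(r)}$ with $r\ge q$, by the
representation theory of ${\rm SL}_2$. In view of Lemma~\ref{lm-free}, it equals $\phi v$ for a unique $\phi\in Z_n$.
By Theorem~\ref{thm-end} and \eqref{eq-bar}, the map $dv_0\mapsto\hc(d)$ is therefore a bijection from the singular
vectors of weight $-\wrho-n\delta$ in $M\otimes k$ to $\sD_k(\bH)_{-n\delta}$. The same holds over $\F_p$.

The singular vectors of this weight form the kernel of an integer matrix. We have shown that the dimension of this kernel
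modulo $p$ is the same for all $p$. Hence the kernel commutes with the passage from $\Z$ to any field.
The map $\hc\!:\cZ_n\to\sD(\bH)_{-n\delta}$ of finitely generated free Abelian groups is bijective modulo every
prime, and so it is bijective.
\end{proof}

Set $\sQ=\hc^{-1}\!:\sD(\bH)\to\cZ$. We extend $\sQ$ to any ring of scalars $R$ and to the completions. In particular,
$\sQ(h)$ is defined for $h\in\bH(R)$, and $\sQ(hh')=\sQ(h)\sQ(h')$.

The proof of the proposition compares $M$ and $V$ in small depths only. A tensor product decomposition in the spirit of
Steinberg removes this restriction. In the next lemma, all modules are taken over an algebraic closure $\bar k$.
For $h\in\bH(\bar k)$, Theorem~\ref{thm-end} provides a unique $\phi_h\in\prod_n(Z_n\otimes\bar k)$ such that
$\overline{\phi_hv}=h\bar v$.

\begin{lm}\label{lm-frob}
We have $\sQ(h)v=\phi_hv$ for each $h\in\bH(\bar k)$.
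\end{lm}
\begin{proof}
Let $M^{[q]}=\{y^q\mid y\in M\}$, a subspace of the $q$-th symmetric power of $M$. For a real root $\beta$, we have
$e_\beta^{(qr)}y^q=(e_\beta^{(r)}y)^q$, and the other divided powers of $e_\beta$ act as zero. Thus $M^{[q]}$ is a
$\bU$-module, generated over $\sD$ by $v_0^q$. The matrix coefficients of $\bJ$ on it are $q$-th powers, so that $\su_+$ acts
as zero.

Set $X=V\otimes M^{[q]}$. The vector $v\otimes v_0^q$ is singular of weight $-\wrho$. It generates $X$ over $\sD$ by
the graded Nakayama lemma, since $X/\su_+X=M^{[q]}$. By \eqref{eq-ch}, $\ch X=\ch M$. Hence $v_0\mapsto v\otimes v_0^q$
defines an isomorphism $M\cong X$.

Consider $y=\phi_hv\otimes(\sQ(h)v_0)^q\in\widehat{X^0}$. All its weight components are singular. By
Proposition~\ref{prop-int}, $y=z(v\otimes v_0^q)$ with $z\in\prod_n(\cZ_n\otimes\bar k)$. Let us compute $y$ modulo the
closure of $\sD(\bJ^+)_+X$. First, we may pass to $X/\su(\bJ^+)_+X=\overline V\otimes M^{[q]}$, where $y$ becomes
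$h\bar v\otimes(\sQ(h)v_0)^q$. By \eqref{eq-bar}, $h\bar v\otimes dy'=d(h\bar v\otimes y')$ for all $d\in\sD(\bJ^+)$ and
$y'\in M^{[q]}$. Moreover, $(\sQ(h)v_0-hv_0)^q$ lies in the closure of $\sD(\bJ^+)_+M^{[q]}$. Therefore
$$
y\equiv hv\otimes(hv_0)^q=h(v\otimes v_0^q),
$$
the equality holding because $h$ is group-like. This means that $\hc(z)=h$, i.e., $z=\sQ(h)$.

The projection of $M^{[q]}$ onto its highest weight line defines a $\sD$-linear map $X\to V$. Applied to the equality
$y=\sQ(h)(v\otimes v_0^q)$, it gives the claim.
\end{proof}

\begin{thm}\label{thm-main}
For each $z\in\cZ\otimes k$, there is a unique $z^\sharp\in Z$ with $z^\sharp v=zv$. The map $z\mapsto z^\sharp$ is a
surjective homomorphism of graded algebras $\cZ\otimes k\to Z$, and $\bT_k$ is the completion of its image.
For every $D$,
$$
\sT_D=\sQ(h_D)^\sharp\quad\text{on }\ \cM_k=\widehat V .
$$
\end{thm}
\begin{proof}
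The weight components of the elements $h\in\bH(\bar k)$ span $\sD(\bH)\otimes\bar k$. By Lemma~\ref{lm-frob},
for each $a\in\sD_k(\bH)$, we thus have $\sQ(a)v\in Zv$ and $\overline{\sQ(a)v}=a\bar v$. So $z^\sharp$ exists.
It is unique, because $v$ generates $V$. Surjectivity follows from Theorem~\ref{thm-end} and \eqref{eq-bar}.
We have $zz'v=z(z'^\sharp v)=z'^\sharp z^\sharp v$, and $Z$ is commutative, so that the map is multiplicative.
The algebra $\bT_k=\cE_k$ is the completion of $Z$ by Lemma~\ref{lm-alg}. Finally, $\sT_D=\phi_{h_D}$ by
Theorem~\ref{thm-end}, and Lemma~\ref{lm-frob} applies.
\end{proof}

\begin{ex}
Take $G={\rm SL}_2$ with the standard basis $\{e,h,f\}$ of $\gt g$. Here $f_1=f$ and $f_0=et^{-1}$.
The vector $(f_0f_1+f_1f_0)v_0$ is singular, and $f_0f_1+f_1f_0=2f_0f_1-ht^{-1}$. Hence
$\sQ(ht^{-1})=-(f_0f_1+f_1f_0)$. If $\pi_x=1-au+\ldots$ and $D=\alpha^\vee x$, then
$$
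\sT_Dv=v+a\,(f_0f_1+f_1f_0)v+(\text{terms of relative weights }-2\delta,-3\delta,\ldots).
$$
Thus the first non-trivial component of a Hecke operator is a multiple of the quadratic Sugawara operator.
\end{ex}

\section{Applications and open questions}

\subsection{Segal--Sugawara operators as sums over rational loops}
Theorem~\ref{thm-main} says that $\kappa_Dv=\sQ(h_D)v$. By Lemma~\ref{lm-free},
\begin{equation}\label{eq-ideal}
\kappa_D-\sQ(h_D)\ \text{ lies in the closure of }\ \sum_{i,\ r\ge q}\sD_kf_i^{(r)}\ \text{ in }\ \widehat\sD_k .
\end{equation}
This ideal is zero in depths less than $q$. Let $Y_{D,w}$ be the finite set of all $g\in G(F)$ such that
$g\in J$ at $\infty$, $g\in Iw$ at $0$, and at any other point $x$, the double coset of $g$ is that of some dominant
$\mu\le\lambda_x$. Substituting \eqref{eq-kappa}, we obtain a type-free formula.

\begin{cl}\label{cl-count}
If all monomials of $P\in k[\bJ]$ are dual to distributions of depth less than $q$, then
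$$
\langle\sQ(h_D),P\rangle=\sum_{w\in\widehat W}(-1)^{|w|}\sum_{g\in Y_{D,w}}P(g).
$$
\end{cl}

The elements $h_D$ span a dense subspace of $k[[H]]$. Hence these sums determine $\sQ$ modulo $p$ in all depths less than $q$.

\subsection{Gaudin algebras}
Let $\mathbb K\supset k$ be an algebraically closed field and $L_1,\ldots,L_n$ finite-dimensional rational
$G_{\mathbb K}$-modules. Choose $a_1,\ldots,a_n\in\mathbb K^\times$ and let loops act on $L=L_1\otimes\ldots\otimes L_n$
through their values at $t=a_j$. Then $\sD$ acts on $L$, and $\cZ$ acts by commuting operators. In characteristic zero, this
is the construction of higher Gaudin Hamiltonians from \cite{FFR}, with $M$ placed at $t=0$ and up to passing to the dual of $L$.
For a coweight $\lambda$, the series
$$
\sQ_\lambda(z)=\sQ\big(\lambda(1-zu)\big)\in\cZ[[z]]
$$
is a generating function of such Hamiltonians. It is defined over $\Z$. Let $\sQ^L_\lambda(z)$ be its image in $\End(L)[[z]]$.

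On the other hand, $L\cong\Hom_\Gamma(\St,L)$ by Lemma~\ref{lm-st}. Formula \eqref{eq-hecke} defines $\sT_{\lambda x}$ on this
space, provided that no $a_j$ lies over $x$. For $G={\rm SL}_2$, $n=1$, a transcendental $a_1$, and $L_1$ dual to a symmetric power,
these are the Hecke operators on Drinfeld cusp forms of level $\Gamma_1(u)$, cf. \cite{Te,LM}.

\begin{thm}\label{thm-gaudin}
Suppose that $|\langle\mu,\alpha^\vee\rangle|<q$ for all weights $\mu$ of $L$ and all roots $\alpha$ of $\gt g$.
Let $\lambda$ be dominant. Then $\sQ^L_\lambda(z)$ is a rational function without finite poles outside
$\{a_1,\ldots,a_n\}$. If $\pi_x=\prod_\xi(1-\xi u)$ and no $\xi$ is one of the $a_j$, then
$$
\sT_{\lambda x}=\prod_\xi\sQ_\lambda^L(\xi)\quad\text{on }\ \Hom_\Gamma(\St,L)\cong L .
$$
\end{thm}
\begin{proof}
Introduce a variable $s$ and evaluate loops at $u=s/a_j$. An element of $\sD$ of weight $\bar\beta-m\delta$ then acts on
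$L[[s]]$ as $s^m$ times its action on $L$. For each $m$, only finitely many $\bar\beta$ contribute. Hence $\widehat\sD_k$ acts
on $L[[s]]$. The operator $f_i^{(r)}$ changes the value of a certain coroot on a weight by $2r$. By our assumption, it
vanishes for $r\ge q$. Now \eqref{eq-ideal} shows that $\kappa_{\lambda x}$ acts on $L[[s]]$ as
$$
\sQ\big(\lambda(\pi_x)\big)=\prod_\xi\sQ^L_\lambda(s\xi).
$$
The element $\kappa_{\lambda x}$ is a finite linear combination of elements of $G(k[u,\pi_x^{-1}])$. So its matrix entries are
polynomials in $s$ and the $\pi_x(s/a_j)^{-1}$. Taking $\pi_x=1-u$, we obtain the first assertion.
For a general $x$, both sides of the identity are rational in $s$ and regular at $s=1$. At this point, $\kappa_{\lambda x}$ acts as
$\sT_{\lambda x}$, see Section~\ref{s-hecke}.
\end{proof}

\subsection{Further directions}
Our arguments use the projective line in an essential way, through Lemma~\ref{lm-st}. They also use
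reduction modulo $p$ in order to bring $\wg$ into play. We do not know the answers to the following questions.

\begin{qn}
Is the Hecke algebra the whole endomorphism algebra of the completed homology for a curve of positive genus?
\end{qn}

\begin{qn}
Is there a description of $\cM$ over $\Z_p$ in terms of $\wg$ that lifts Theorems~\ref{thm-weyl} and \ref{thm-main}?
\end{qn}

\begin{qn}
What replaces the Gaudin model in Theorem~\ref{thm-gaudin} when the weights of $L$ are not bounded by $q$?
\end{qn}

\end{document}
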